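\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\GE}{\mathrm{GE}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}

\begin{document}

\title[Larkin correlations for minimal surfaces]{Larkin correlations for minimal surfaces in random environment at every disorder strength for dimensions $d\ge5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the ground state of a harmonic interface over $\Z^d$ in a smooth Gaussian random potential. For $d\ge5$ and any strength of the disorder, we construct its infinite-volume limit and prove that the height covariance is asymptotic to a positive multiple of $|x|^{4-d}$, as the linearised (Larkin) theory predicts. The ground energy satisfies a central limit theorem. Both proofs act on the disorder one or two sites at a time. In every dimension and codimension we also show that the ground state has a log-concave law and is dominated by the Larkin field. It follows that for $d=4$ typical heights lie between two powers of $\log L$.

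\medskip\noindent\textsc{R\'esum\'e.} Pour l'\'etat fondamental d'une interface harmonique dans un potentiel gaussien r\'egulier, en dimension $d\ge5$ et pour toute intensit\'e du d\'esordre, nous montrons que la covariance des hauteurs \'equivaut \`a un multiple de $|x|^{4-d}$ et que l'\'energie v\'erifie un th\'eor\`eme central limite. En dimension $4$, les hauteurs sont encadr\'ees par deux puissances de $\log L$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

The subject of this paper is the harmonic minimal surface in a random environment, also called the elastic manifold at zero temperature. It has $d$ internal dimensions and $n$ height components. For $d=1$ it is the ground state of a directed polymer, and for $n=1$ it models a domain wall in a disordered ferromagnet.

Fix $b\in C_c^\infty(\R^n)$ with $\int b\neq0$, and write $b_x:=b(\cdot-x)$. Let $(W_v)_{v\in\Z^d}$ be independent white noises on $\R^n$. The random potential above the site $v$ is
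\[
\eta_v(x):=W_v(b_x),\qquad \E[\eta_v(x)\eta_v(y)]=:R(x-y).
\]
The size of $b$ is the strength of the disorder, and it is never assumed to be small. For a finite $\Lambda\subset\Z^d$ and $\phi:\Z^d\to\R^n$ vanishing outside $\Lambda$, set
\begin{equation}\label{H}
H_\Lambda(\phi):=\frac12\|\nabla\phi\|^2+\sum_{v\in\Lambda}\eta_v(\phi_v),\qquad
\|\nabla\phi\|^2:=\sum_{\{u,v\}:\,u\sim v}|\phi_u-\phi_v|^2 .
\end{equation}
The minimiser $\phi^\Lambda$ is the \emph{ground state}, and the minimum $\GE_\Lambda$ is the \emph{ground energy}. We write $\Lambda_L:=\{-L,\dots,L\}^d$ and $(f,g):=\sum_v f_v\cdot g_v$. Constants $c,C$ depend only on $d,n,b$.

Let $\Delta\phi_v:=\sum_{u\sim v}(\phi_u-\phi_v)$. Let $G_\Lambda$ be the inverse of $-\Delta$ with zero boundary values and, for $d\ge3$, let $G$ be its analogue on $\Z^d$. The Euler--Lagrange equation reads
\begin{equation}\label{EL}
\phi^\Lambda=G_\Lambda F^\Lambda,\qquad F^\Lambda_v:=-\nabla\eta_v(\phi_v^\Lambda).
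\end{equation}
Larkin \cite{L70} proposed to evaluate the force $F_v$ at height zero. This gives the Gaussian field $\phi^{\rm Lar}:=-G_\Lambda(\nabla\eta_v(0))_v$, whose covariance is a multiple of $G_\Lambda^2$. For $d\ge5$ it decays like $|x|^{4-d}$, as in the membrane model.

The approximation is uncontrolled, since $H_\Lambda$ is not convex and has many local minima. It is known to fail for $d<4$. Renormalisation group arguments predict that it gives the correct decay for $d>4$, with a modified amplitude, and that there are logarithmic corrections for $d=4$; see \cite{F86} and the discussion in \cite{DEHP24}.

The best rigorous results that we know are due to Dembin, Elboim, Hadas and Peled \cite{DEHP24}. For $d\ge5$ they prove that the heights are of order one. They bound the average height over $\Lambda_L$ by $L^{(4-d)/4}$, whereas the Larkin theory gives $L^{(4-d)/2}$. For $d=4$ they prove an upper bound $\log L$ on the heights, and a lower bound $(\log\log L)^{1/(4+n)}$ for a positive fraction of them. The prediction for $d=4$ and $n=1$ is $(\log L)^{0.2083\ldots}$.

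Our first result compares the ground state with the Larkin field from both sides. Put $\kappa:=\sup_{|e|=1}\|e\cdot\nabla b\|_{L^2}^2$.

\begin{theorem}\label{T1}
Let $d,n\ge1$, let $\Lambda\subset\Z^d$ be finite and let $f:\Lambda\to\R^n$.
\begin{enumerate}
\item[(i)] The law of $\phi^\Lambda$ is centred and log-concave.
\item[(ii)] $\E\big[e^{(\phi^\Lambda,f)}\big]\le\E\big[e^{(\phi^{\rm Lar},f)}\big]\le\exp\big(\frac\kappa2\|G_\Lambda f\|^2\big)$.
\item[(iii)] For $h\ge1$ let $\cB_h:=\{v\in\Lambda:\E|\phi^\Lambda_v|^2\le h^2\}$. Then
\[
c\,h^{-2-n}\sum_{v\in\cB_h}|(G_\Lambda f)_v|^2\le\E\big[(\phi^\Lambda,f)^2\big]\le\kappa\|G_\Lambda f\|^2 .
\]
\end{enumerate}
\end{theorem}

For $d\ge5$ the upper bound shows that $\cB_h=\Lambda$ for a constant $h$. The covariance of $\phi^\Lambda$ is then comparable to $G_\Lambda^2$ as a quadratic form, and the average height over $\Lambda_L$ has exact order $L^{(4-d)/2}$. In the critical dimension we improve both bounds of \cite{DEHP24}.

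\begin{theorem}\label{T2}
Let $d=4$ and $n\ge1$. Then $\E|\phi_v^{\Lambda_L}|^2\le C\log L$ for all $v$ and $L\ge2$. Moreover, for $\eps\in(0,1)$,
\[
\limsup_{L\to\infty}\frac1{|\Lambda_L|}\sum_{v\in\Lambda_L}\P\Big(|\phi^{\Lambda_L}_v|\le\eps(\log L)^{\frac1{4+n}}\Big)\le C\sqrt\eps .
\]
\end{theorem}

Our main result gives the exact decay of correlations for interfaces. Call $\phi:\Z^d\to\R$ a \emph{ground configuration} if no change at finitely many sites lowers its energy.

\begin{theorem}\label{T3}
Let $d\ge5$ and $n=1$. There is a ground configuration $\phi$, which is a centred, translation-covariant function of $\eta$, such that
\begin{equation}\label{conv}
\frac1{|\Lambda_L|}\sum_{v\in\Lambda_L}\E|\phi_v^{\Lambda_L}-\phi_v|^p\xrightarrow[L\to\infty]{}0\qquad\text{for all }p\ge1 .
\end{equation}
The forces $F_v:=-\eta_v'(\phi_v)$ have absolutely summable covariances, and $\sigma^2:=\sum_v\E[F_0F_v]$ lies in $(0,\kappa]$. As $|x|\to\infty$,
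\begin{equation}\label{main}
\E[\phi_0\phi_x]=\big(\sigma^2+o(1)\big)\,\frac{\Gamma(\frac d2-2)}{16\,\pi^{d/2}}\;|x|^{4-d}.
\end{equation}
\end{theorem}

We also determine the fluctuations of the ground energy.

\begin{theorem}\label{T4}
Let $d\ge5$ and $n=1$. Then $|\Lambda_L|^{-1/2}\big(\GE_{\Lambda_L}-\E[\GE_{\Lambda_L}]\big)$ converges in distribution to a centred Gaussian variable with positive variance.
\end{theorem}

By \eqref{main}, the rescaled heights have the limiting covariance of the continuum membrane model. We do not prove that their scaling limit is Gaussian. The exact power of $\log L$ for $d=4$ also remains open, and so does \eqref{main} for $n\ge2$.

\section{Outline, main ideas and comparison to the literature}

Our starting point is the method of Lygkonis and Zygouras \cite{LZ22} for the log-partition function of the directed polymer in $d\ge3$. They found that global estimates lose the correlation structure needed to reach the correct power of the system size. They recovered it by writing the observable as a sum of martingale differences, one for each site, and resampling the disorder at that site. Each term is then controlled by a random walk quantity.

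The same loss occurs here, since the exponent $(4-d)/4$ comes from a global concentration bound on the ground energy. We therefore work site by site. Theorem \ref{T4} uses the decomposition of \cite{LZ22} directly. For the heights, \eqref{EL} already provides a decomposition of this kind, because $F_v$ has mean zero given the disorder at all other sites. We use the infinitesimal form of resampling, Gaussian integration by parts, in two ways.

Acting at \emph{one} site gives $|\E[\phi_uF_v]|\le\kappa\,G(u,v)$. Hence $\E[\phi_0\phi_x]$ is at most a constant times $\sum_vG(0,v)G(x,v)$, the mean number of intersections of two random walks. This has the correct order, but it does not identify a constant.

Acting at \emph{two} sites expresses $\E[F_uF_v]$ as a weighted sum of $2\times2$ minors of the Hessian of the ground energy. The main new observation is that all these minors are nonnegative, because ground states are ordered. The weights have no fixed sign. However, we can build an auxiliary field whose weights are positive and larger. That field is negatively correlated, so its covariances are summable, and the summability passes to the forces.

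Theorem \ref{T1} rests on a simpler fact. Translating a white noise is a rotation of Gaussian space, and the ground energy is a concave function of the noise. The resulting Jacobian has the form $\det(I+\text{antisymmetric})$, so it is at least one.

Several ingredients are borrowed.
\begin{itemize}
\item The shift symmetry \eqref{shift} goes back at least to \cite{SVBO88} and is the main tool of \cite{DEHP24}.
\item Changes of variables on Gaussian space are treated in \cite{UZ00}. Lower bounds by projection on the first chaos are in the spirit of \cite{SS85,WA90}.
\item The ordering of minimisers is the principle behind Aubry--Mather theory \cite{M86,B89}.
\item The summability of negative covariances is classical \cite{N84}.
\item Central limit theorems for quasi-local functionals appear in \cite{P01} and, for the random field Ising model, in \cite{C19}.
\end{itemize}
Related work treats linear disorder, for which the problem is convex \cite{DHP23}, and the mean-field limit of the elastic manifold \cite{BBM24}. The upper bounds of \cite{DEHP24} hold for more general disorder than ours, and for $d\le3$ they are stronger than Theorem \ref{T1}.

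\section{Comparison with the Larkin field}

This section contains the proofs of Theorems \ref{T1} and \ref{T2}. We begin with some facts used throughout the paper.

If $\zeta$ is a smooth stationary Gaussian process, then $\sup_x|\zeta(x)|/(1+|x|)$ has all moments. Hence $H_\Lambda$ attains its minimum. The minimiser is almost surely unique by \cite[Lemma 2.6]{KP90}, which applies to continuous Gaussian processes with nondegenerate increments.

For a finite set $\Gamma\subset\R^n$ containing $0$, let $\phi^{\Lambda,\Gamma}$ minimise $H_\Lambda$ over $\Gamma^\Lambda$. Comparison with the zero configuration bounds $\phi^{\Lambda,\Gamma}$ by a random variable that has all moments and does not depend on $\Gamma$. Along the grids $\Gamma=2^{-k}\Z^n\cap[-k,k]^n$ we therefore have
\begin{equation}\label{grid}
\phi^{\Lambda,\Gamma}\longrightarrow\phi^\Lambda\qquad\text{almost surely and in every }L^p .
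\end{equation}
The same convergence holds for $\zeta(\phi_v^{\Lambda,\Gamma})$ and, when $n=1$, for the integral of $\zeta$ from $0$ to $\phi_v^{\Lambda,\Gamma}$.

All of this remains true for the minimiser $\phi^{\Lambda,f}$ of $H_\Lambda(\phi)-(f,\phi)$, with $f$ deterministic. Completing the square and using the stationarity of each $\eta_v$ gives
\begin{equation}\label{shift}
\big(\phi^{\Lambda,f}-G_\Lambda f,\ (\nabla\eta_v(\phi_v^{\Lambda,f}))_v\big)\overset{\rm law}=\big(\phi^\Lambda,\ (\nabla\eta_v(\phi_v^\Lambda))_v\big).
\end{equation}

The next lemma is the basis of Theorem \ref{T1}.

\begin{lemma}\label{rot}
Let $\xi$ be a standard Gaussian vector in $\R^N$ and let $A$ be an antisymmetric matrix. Let $U$ be the minimum of finitely many affine functions, with $|A\nabla U|\le\rho$ almost everywhere. Then $X:=\langle\xi,A\nabla U(\xi)\rangle$ satisfies, for all $g\in\R^N$,
\[
\E[X]=0,\qquad \E\big[X\langle\xi,g\rangle\big]=\E\langle A\nabla U(\xi),g\rangle,\qquad \E[e^X]\le e^{\rho^2/2}.
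\]
\end{lemma}

\begin{proof}
By mollification we may assume that $U$ is smooth and concave, with bounded first and second derivatives. Put $Q:=-\nabla^2U\ge0$. The vector field $A\nabla U$ has divergence $-\operatorname{tr}(AQ)=0$, so the first two claims follow by Gaussian integration by parts.

The map $T(\xi):=\xi-A\nabla U(\xi)$ has Jacobian
\[
\det(I+AQ)=\det\big(I+Q^{1/2}AQ^{1/2}\big)\ge1,
\]
because $Q^{1/2}AQ^{1/2}$ is antisymmetric. Moreover $T$ is proper, being a bounded perturbation of the identity. It is therefore a diffeomorphism of $\R^N$, and a change of variables gives
\[
1=\E\Big[e^{X-\frac12|A\nabla U|^2}\det(I+AQ)\Big]\ge e^{-\rho^2/2}\,\E[e^X].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Set $s:=G_\Lambda f$, so that $(\phi^\Lambda,f)=(F^\Lambda,s)$.

\medskip\noindent\textbf{(Step 1) - Gaussian domination.}
Regard $W=(W_v)_{v\in\Lambda}$ as an isonormal process on $\bigoplus_{v\in\Lambda}L^2(\R^n)$. Write $b_\phi:=(b_{\phi_v})_{v\in\Lambda}$. On smooth compactly supported elements define the antisymmetric operator $(Ag)_v:=s_v\cdot\nabla g_v$. Then
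\[
(F^\Lambda,s)=W(Ab_{\phi^\Lambda}),\qquad
\|Ab_\phi\|^2=\sum_v\|s_v\cdot\nabla b\|^2_{L^2}=\E\big[(\phi^{\rm Lar},f)^2\big]\le\kappa\|s\|^2 .
\]

Fix a grid $\Gamma$ and a smooth compactly supported $g$. Consider the finite-dimensional space spanned by $g$ and by all $b_\phi$ and $Ab_\phi$ with $\phi\in\Gamma^\Lambda$. Let $\xi$ be the restriction of $W$ to this space. The compression of $A$ to the space is antisymmetric and agrees with $A$ on each $b_\phi$.

We apply Lemma \ref{rot} to
\[
U(\xi):=\min_{\phi\in\Gamma^\Lambda}\Big\{\frac12\|\nabla\phi\|^2+\langle\xi,b_\phi\rangle\Big\},
\]
whose gradient is almost surely $b_{\phi^{\Lambda,\Gamma}}$. Refining the grid, and using \eqref{grid} and Fatou's lemma, we obtain (ii). We also obtain $\E[F^\Lambda]=0$, so $\phi^\Lambda$ is centred. Expanding (ii) at $f=0$ gives the upper bound in (iii). Finally, for $g\in C_c^\infty(\R^n)$ and $v\in\Lambda$,
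\begin{equation}\label{chaos}
\E\big[(F^\Lambda,s)\,W_v(g)\big]=-\E\int b(y-\phi^\Lambda_v)\;s_v\cdot\nabla g(y)\dd y .
\end{equation}

\medskip\noindent\textbf{(Step 2) - The lower bound.}
Fix $\theta\in C_c^\infty(\R^n)$ equal to $1$ on the ball of radius $2$. Let $r:=Kh$, where $K$ is a large constant. For $v\in\cB_h$ with $s_v\neq0$, put $e_v:=s_v/|s_v|$ and $g_v(y):=(e_v\cdot y)\,\theta(y/r)$. Then $\|g_v\|^2_{L^2}\le Cr^{2+n}$ and $|\nabla g_v|\le C$, with $C$ independent of $K$.

The function $x\mapsto\int b(y-x)\,e_v\cdot\nabla g_v(y)\dd y$ is bounded by $C$. For large $K$ it equals $\int b$ on $\{|x|\le r\}$. Since $\P(|\phi_v^\Lambda|>r)\le K^{-2}$, formula \eqref{chaos} shows that, for large $K$,
\[
\big|\E[(F^\Lambda,s)\,W_v(g_v)]\big|\ge\tfrac12|s_v|\,\big|\textstyle\int b\,\big| .
\]
The variables $W_v(g_v)$ are orthogonal, so Bessel's inequality gives the lower bound in (iii).

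\medskip\noindent\textbf{(Step 3) - Log-concavity.}
For $\beta>0$, let $p_\beta$ be the disorder average of the Gibbs density proportional to $e^{-\beta H_\Lambda}$. For fixed $\phi$, the field $(\eta_v(\phi_v+\cdot))_v$ has the law of $\eta$. Therefore
\[
p_\beta(\phi)=\E\bigg[\Big(\int\exp\Big\{-\beta\Big(\tfrac12\|\nabla\psi\|^2-(\Delta\phi,\psi)+\sum_{v\in\Lambda}\big(\eta_v(\psi_v)-\eta_v(0)\big)\Big)\Big\}\dd\psi\Big)^{-1}\bigg].
\]
The exponent is affine in the pair $(\phi,\eta)$. By H\"older's inequality, the quantity inside the expectation is jointly log-concave in this pair. Pr\'ekopa's theorem states that integrating out one variable against a Gaussian measure preserves log-concavity; see \cite{Pr73}, and \cite{Bo74} for infinite dimensions. Hence $p_\beta$ is log-concave.

As $\beta\to\infty$, the Gibbs measure converges almost surely to the point mass at $\phi^\Lambda$. Weak limits of log-concave measures are log-concave \cite{Bo74}, which proves (i).
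\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Write $\Lambda=\Lambda_L$. We use standard estimates for the Green function \cite[Chapters 4 and 6]{LL10}. The upper bound follows from Theorem \ref{T1}(iii), since $\sum_wG_\Lambda(v,w)^2\le C\log L$.

For the lower bound, fix $h\ge1$. Let $\cB$ be the set of sites of $\cB_h$ at distance at least $2\sqrt L$ from $\Lambda^c$, in the supremum norm. For $v\in\cB$ and $|v-w|_\infty\le\sqrt L$ we have $G_\Lambda(v,w)\ge c(1+|v-w|)^{-2}$. Apply Theorem \ref{T1}(iii) with $f$ a unit vector at $v$, and sum over $v\in\cB$. This gives
\[
h^{4+n}|\cB|\ge c\sum_{v,w\in\cB}G_\Lambda(v,w)^2\ge c\sum_{r}r^{-4}\sum_{D}|\cB\cap D|^2\ge c\log L\,\frac{|\cB|^2}{|\Lambda|}.
\]
Here $r$ runs over the powers of two up to $\sqrt L$, and $D$ runs over the dyadic cubes of side $r$. The last step is the Cauchy--Schwarz inequality. Consequently
\[
|\cB_h|/|\Lambda|\le Ch^{4+n}/\log L+CL^{-1/2}.
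\]

If $v\notin\cB_h$, some coordinate of $\phi_v^\Lambda$ has variance at least $h^2/n$. That coordinate is log-concave, and a log-concave density on $\R$ is bounded by the inverse of its standard deviation \cite[Lemma 5.5]{LV07}. Thus $\P(|\phi^\Lambda_v|\le t)\le2t\sqrt n/h$. Taking $h=\sqrt\eps\,(\log L)^{1/(4+n)}$ and $t=\sqrt\eps\,h$ completes the proof.
\end{proof}

\section{Correlations and energy fluctuations above four dimensions}

From now on $n=1$, so that $\kappa=-R''(0)=\sup|R''|$. Theorems \ref{T3} and \ref{T4} will follow from three propositions. The first two hold in every dimension.

\begin{proposition}[One site]\label{one}
For every finite $\Lambda$ and $u,v\in\Lambda$, we have $|\E[\phi_u^\Lambda F_v^\Lambda]|\le\kappa\,G_\Lambda(u,v)$.
\end{proposition}

\begin{proposition}[Two sites]\label{two}
There exist a Schwartz function $\tilde b$ and a constant $K$ with the following property. Put $\tilde\eta_v(y):=W_v(\tilde b(\cdot-y))$ and $\Psi_v^\Lambda:=\int_0^{\phi_v^\Lambda}\tilde\eta_v(y)\dd y$. Then, for every finite $\Lambda$ and all $u\neq v$ in $\Lambda$,
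\begin{equation}\label{sign}
\big|\E[F_u^\Lambda F_v^\Lambda]\big|\le-K^2\,\E[\Psi_u^\Lambda\Psi_v^\Lambda].
\end{equation}
\end{proposition}

\begin{proposition}[Infinite volume]\label{inf}
Let $d\ge5$. There is a ground configuration $\phi$, which is a translation-covariant function of $\eta$, such that \eqref{conv} holds. Moreover, $|\Lambda_\ell|^{-1}\sum_{v\in\Lambda_\ell}\phi_v\to0$ in $L^2$ as $\ell\to\infty$.
\end{proposition}

The ground state is a discontinuous function of the disorder, so we need a regularisation. Averaging over a small uniform force provides one that preserves the ordering of ground states.

Fix $\Lambda$ and a grid $\Gamma=\{x_0<\dots<x_M\}$ containing $0$. Put $I_i:=[x_{i-1},x_i]$ and $z_{v,i}:=\eta_v(x_i)-\eta_v(x_{i-1})$. Translates of $b$ are linearly independent, so the Gaussian vector $z$ has a density. For $\phi\in\Gamma^\Lambda$ let
\[
\ind_\phi:=(\ind_{\phi_v\ge x_i})_{v\in\Lambda,\,1\le i\le M},\qquad S(\phi):=\sum_{v\in\Lambda}\phi_v,\qquad
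H_z(\phi):=\tfrac12\|\nabla\phi\|^2+\langle z,\ind_\phi\rangle .
\]
Then $H_z$ and $H_\Lambda$ differ by a term that does not depend on $\phi$. Let $\phi(t)$ be a minimiser of $H_z-tS$ over $\Gamma^\Lambda$. Fix $\eps>0$, and denote by a bar the average over $t\in[0,\eps]$. Define
\[
U(z):=\overline{\min(H_z-tS)},\qquad C^{uv}_{ik}:=-\partial_{u,i}\partial_{v,k}U,
\]
where $\partial_{v,k}$ is the derivative in $z_{v,k}$.

\begin{lemma}\label{TP}
The gradient $\nabla U=\overline{\ind_{\phi(t)}}$ is Lipschitz. For almost every $z$ and all $u,v\in\Lambda$, the matrix $C^{uv}$ has nonnegative entries, and
\begin{equation}\label{minor}
C^{uv}_{ik}C^{uv}_{jl}-C^{uv}_{il}C^{uv}_{jk}\ge0\qquad\text{whenever }i<j\text{ and }k<l .
\end{equation}
\end{lemma}

\begin{proof}
We use the inequality
\begin{equation}\label{sub}
(a\vee a'-c\vee c')^2+(a\wedge a'-c\wedge c')^2\le(a-c)^2+(a'-c')^2 .
\end{equation}
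Suppose that $z_{v,i}-t|I_i|>z'_{v,i}-t'|I_i|$ for all $(v,i)$. Then every minimiser for $(t,z)$ lies below every minimiser for $(t',z')$. Otherwise, replace the first by the minimum of the two and the second by their maximum. By \eqref{sub} this does not increase the sum of the gradient terms, and it strictly decreases the sum of the linear terms.

It follows that there are finite thresholds $\alpha_{v,i}(z)$ such that $\phi_v(t)\ge x_i$ for $t>\alpha_{v,i}$ and $\phi_v(t)<x_i$ for $t<\alpha_{v,i}$. The same comparison shows that these thresholds are Lipschitz in $z$. The minimiser is unique for all but finitely many $t$. Differentiating under the average, we find that
\[
\partial_{v,i}U=\eps^{-1}\big|[0,\eps]\cap(\alpha_{v,i},\infty)\big|,
\]
which is Lipschitz.

Three distinct vectors with entries in $\{0,1\}$ are affinely independent. Hence, for $z$ outside finitely many hyperplanes, no three of the lines $t\mapsto H_z(\phi)-tS(\phi)$ have a common point. As $t$ increases, the minimiser then runs through a chain $\phi^0\le\dots\le\phi^r$ that is locally constant in $z$. Step $p$ of the chain takes place at
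\[
t_p=\frac{H_z(\phi^p)-H_z(\phi^{p-1})}{S(\phi^p)-S(\phi^{p-1})}.
\]
Let $p(v,i)$ be the step at which the height at $v$ reaches $x_i$ or above. It is nondecreasing in $i$, and $\alpha_{v,i}=t_{p(v,i)}$. Differentiating $t_p$ gives, for almost every $z$,
\[
C^{uv}_{ik}=\sum_p\frac{\ind_{0<t_p<\eps}}{\eps\,\big(S(\phi^p)-S(\phi^{p-1})\big)}\;\ind_{p(u,i)=p(v,k)=p}\ \ge0 .
\]

If $C^{uv}_{il}C^{uv}_{jk}=0$, then \eqref{minor} is clear. Otherwise
\[
p(u,i)=p(v,l)\ge p(v,k)=p(u,j)\ge p(u,i).
\]
In that case the four entries are equal and the minor vanishes.
\end{proof}

We now set up the integration by parts. Let $\zeta_v$ be the convolution of $W_v$ with a fixed Schwartz function, and assume that $\E[\eta_v(x)\zeta_v(y)]=\varrho(x-y)$ with $\varrho$ even. The choice $\zeta_v=\eta_v''$ corresponds to $\varrho=R''$. Define
\[
\zeta_{v,i}:=\int_{I_i}\zeta_v,\qquad \pi_{v,i}:=\partial_{v,i}U-\ind_{x_i\le0},\qquad
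\Phi_v:=\overline{\int_0^{\phi_v(t)}\zeta_v}=\sum_i\zeta_{v,i}\,\pi_{v,i},
\]
and
\begin{equation}\label{a}
a_{ji}:=\E[z_{v,j}\,\zeta_{v,i}]=\int_{I_j}\int_{I_i}\varrho'(x-y)\dd y\dd x .
\end{equation}
The matrix $a$ is antisymmetric, because $\varrho'$ is odd, while $\partial_{v,j}\pi_{v,i}$ is symmetric in $(i,j)$. Integration by parts in $W_v$ therefore gives, for Lipschitz $g$,
\begin{equation}\label{ibp}
\E\big[\Phi_v\,g(z)\big]=\sum_{i,j}a_{ji}\,\E\big[\pi_{v,i}\,\partial_{v,j}g\big].
\end{equation}
The same computation with the other sites frozen shows that
\begin{equation}\label{cen}
\E[\Phi_v\mid W_w,\ w\neq v]=0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{one}]
Take $\zeta_v=\eta_v''$, so that $\overline{\eta_v'(\phi_v(t))}=\eta_v'(0)+\Phi_v$. Let $g:=\overline{\phi_u(t)}=x_0+\sum_i|I_i|\,\partial_{u,i}U$. By Lemma \ref{TP}, $g$ is Lipschitz and $\partial_{v,j}g\le0$.

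We have $\E[z_{v,j}\eta_v'(0)]=-\int_{I_j}R''$. Combining this with \eqref{a} and \eqref{ibp},
\[
\E\Big[\overline{\eta_v'(\phi_v(t))}\;g\Big]=-\sum_j\E\Big[\partial_{v,j}g\;\overline{\int_{I_j}R''(x-\phi_v(t))\dd x}\Big].
\]
The absolute value of the right-hand side is at most $-\kappa\sum_j|I_j|\,\E[\partial_{v,j}g]$.

Now add a force $\tau\in[0,1]$ at the site $v$, that is, replace $z_{v,j}$ by $z_{v,j}-\tau|I_j|$ in the minimisation. The computation above is unchanged, and the last bound equals $\kappa\,\partial_\tau\E[g]$. Integrate over $\tau$, let $\eps\to0$, and refine the grid. Writing $\phi^\tau:=\phi^{\Lambda,\tau\delta_v}$, we obtain
\[
\Big|\int_0^1\E\big[\eta_v'(\phi^\tau_v)\,\phi^\tau_u\big]\dd\tau\Big|\le\kappa\,\E\big[\phi^1_u-\phi^0_u\big].
\]
By \eqref{shift}, the right-hand side equals $\kappa\,G_\Lambda(u,v)$. By \eqref{shift} and $\E[F_v^\Lambda]=0$, the integrand equals $-\E[F_v^\Lambda\phi_u^\Lambda]$ for every $\tau$.
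\end{proof}

\begin{proof}[Proof of Proposition \ref{two}]
The proof has three steps.

\medskip\noindent\textbf{(Step 1) - The covariance as a sum of minors.}
Let $u\neq v$ and write $C:=C^{uv}$. Suppose first that $U$ is smooth. Integrating by parts in both $W_u$ and $W_v$,
\[
\E[\Phi_u\Phi_v]=\sum_{i,j,k,l}a_{ji}\,a_{lk}\,\E\big[\partial_{u,j}\partial_{v,l}(\pi_{u,i}\,\pi_{v,k})\big].
\]
Expand the derivative by the product rule. A term in which $\partial_{u,j}$ falls on $\pi_{u,i}$ is symmetric in $(i,j)$, so it sums to zero. The same holds when $\partial_{v,l}$ falls on $\pi_{v,k}$. The only remaining term is $\partial_{v,l}\pi_{u,i}\,\partial_{u,j}\pi_{v,k}=C_{il}C_{jk}$. Using the antisymmetry of $a$ once more,
\begin{equation}\label{minors}
\E[\Phi_u\Phi_v]=-2\sum_{i<j}\sum_{k<l}a_{ji}\,a_{lk}\,\E\big[C_{ik}C_{jl}-C_{il}C_{jk}\big].
\end{equation}
For the actual $U$, apply this identity to mollifications. Their gradients converge uniformly, and their Hessians converge boundedly and almost everywhere, since $\nabla U$ is Lipschitz. Hence \eqref{minors} holds for $U$.

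\medskip\noindent\textbf{(Step 2) - A dominating kernel.}
Since $\int b\neq0$, the Fourier transform of $b$ has no zero on some interval $[-\rho,\rho]$. Let $\psi$ be the Fourier transform of a nonzero, nonnegative, even, smooth function with small support. If that support is small enough, then $\psi>0$ on the support of $R$, and $\psi^2$ has its spectrum in $(-\rho,\rho)$. Put
\[
\tilde\varrho(x):=\int_{|x|}^\infty y\,\psi(y)^2\dd y,\qquad\text{so that}\qquad\tilde\varrho'(x)=-x\,\psi(x)^2 .
\]
This is an even Schwartz function with spectrum in $(-\rho,\rho)$. Dividing in Fourier space, we find a real Schwartz function $\tilde b$ such that $\int b(w-x)\,\tilde b(w-y)\dd w=\tilde\varrho(x-y)$. Thus $\zeta_v=\tilde\eta_v$ is an admissible choice, with kernel $\tilde\varrho$.

The function $R'''$ is smooth, odd and compactly supported. Hence there is a constant $K$ such that $|R'''(x)|\le-K\tilde\varrho'(x)$ for all $x\ge0$. Let $a$ and $\tilde a$ be the matrices \eqref{a} for $R''$ and $\tilde\varrho$. Then
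\begin{equation}\label{dom}
|a_{ji}|\le-K\,\tilde a_{ji}\qquad\text{for }i<j .
\end{equation}

\medskip\noindent\textbf{(Step 3) - Conclusion.}
Let $\Phi$ and $\tilde\Phi$ correspond to $\eta''$ and $\tilde\eta$. By \eqref{minor}, \eqref{minors} and \eqref{dom},
\[
\big|\E[\Phi_u\Phi_v]\big|\le-K^2\,\E[\tilde\Phi_u\tilde\Phi_v].
\]
By \eqref{cen} and independence, $\E[\Phi_u\Phi_v]=\E[(\eta_u'(0)+\Phi_u)(\eta_v'(0)+\Phi_v)]$. Now let $\eps\to0$ and then refine the grid. In every $L^p$, the variable $\eta_v'(0)+\Phi_v$ converges to $-F_v^\Lambda$, and $\tilde\Phi_v$ converges to $\Psi_v^\Lambda$. This proves \eqref{sign}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inf}]
For $d\ge5$, Theorem \ref{T1}(ii) bounds every moment of $\phi_v^\Lambda$, uniformly in $v$ and $\Lambda$.

\medskip\noindent\textbf{(Step 1) - Limit points.}
Consider the pair $(\eta,\phi^{\Lambda_L})$ seen from a uniformly chosen site of $\Lambda_L$. These laws are tight. Under any limit point, $(\eta,\phi)$ is stationary, $\eta$ has its original law, and $\phi$ is a ground configuration with all moments. Theorem \ref{T1}(iii) and $0\le G_\Lambda\le G$ also give
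\begin{equation}\label{avg}
\E\Big[\Big(|\Lambda_\ell|^{-1}\sum_{v\in\Lambda_\ell}\phi_v\Big)^2\Big]\le\kappa\,|\Lambda_\ell|^{-2}\,\|G\ind_{\Lambda_\ell}\|^2\le C\ell^{4-d}.
\end{equation}

\medskip\noindent\textbf{(Step 2) - Uniqueness.}
Take two limit points, and couple them so that $\phi$ and $\phi'$ are conditionally independent given $\eta$. The triple $(\eta,\phi,\phi')$ is stationary. For a square-integrable field $\chi$ that is jointly stationary with this triple, define the energy density
\[
\mathsf e(\chi):=\E\Big[\frac12\sum_{i=1}^d(\chi_{e_i}-\chi_0)^2+\eta_0(\chi_0)\Big].
\]
Replacing $\phi$ by $\chi$ in $\Lambda_\ell$ changes the expected energy by $|\Lambda_\ell|(\mathsf e(\chi)-\mathsf e(\phi))+O(\ell^{d-1})$. This change is nonnegative, so $\phi$ minimises $\mathsf e$. The same holds for $\phi'$. By \eqref{sub},
\[
\mathsf e(\phi\vee\phi')+\mathsf e(\phi\wedge\phi')\le\mathsf e(\phi)+\mathsf e(\phi').
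\]
Hence $\chi:=\phi\vee\phi'$ is also a minimiser.

Perturb $\chi$ by a small multiple of the stationary field $\operatorname{sign}(-\Delta\chi_v+\eta_v'(\chi_v))$. The derivative of $\mathsf e$ in this direction is $\E|-\Delta\chi_0+\eta_0'(\chi_0)|$, and it must vanish. Thus $\chi$ solves the same Euler--Lagrange equation as $\phi$.

Let $w:=\chi-\phi\ge0$. If $w_v=0$, the two equations give $\Delta w_v=0$, so $w$ vanishes at the neighbours of $v$. Therefore either $w\equiv0$, or $w=\phi'-\phi>0$ everywhere. The second event, call it $\mathcal A$, is translation invariant. By stationarity and \eqref{avg},
\[
\E[w_0]=\E\Big[\ind_{\mathcal A}\,|\Lambda_\ell|^{-1}\sum_{v\in\Lambda_\ell}(\phi'_v-\phi_v)\Big]\xrightarrow[\ell\to\infty]{}0 .
\]
So $\phi'\le\phi$, and by symmetry $\phi=\phi'$.

\medskip\noindent\textbf{(Step 3) - Convergence.}
By Step 2 the limit point is unique. Coupling it with itself shows that $\phi$ is a measurable function of $\eta$, and stationarity makes this function translation covariant.

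The law of the environment seen from the random site does not depend on $L$. We may therefore approximate $\phi_0(\eta)$ in probability by continuous functions of $\eta$, uniformly in $L$. Convergence in law of the pair then implies that $\phi^{\Lambda_L}-\phi$, evaluated at the random site, tends to zero in probability. The uniform moment bounds give \eqref{conv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\phi$ be the field of Proposition \ref{inf}. It is centred by \eqref{conv} and Theorem \ref{T1}(i). Define
\[
\Psi_v:=\int_0^{\phi_v}\tilde\eta_v,\qquad \gamma(v):=\E[F_0F_v],\qquad m(v):=\E[\phi_0F_v].
\]
Average the finite-volume estimates over translations and use \eqref{conv}. Propositions \ref{one} and \ref{two}, together with Theorem \ref{T1}(iii) for $f=-\Delta s$, give
\begin{equation}\label{lim}
|m(v)|\le\kappa\,G(v),\qquad |\gamma(v)|\le-K^2\,\E[\Psi_0\Psi_v]\ \ (v\neq0),\qquad c\|s\|^2\le\E[(F,s)^2]\le\kappa\|s\|^2
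\end{equation}
for all finitely supported $s$.

\medskip\noindent\textbf{(Step 1) - Summability.}
The field $\Psi$ is stationary, and $\E[\Psi_0\Psi_v]\le0$ for $v\ne0$. Hence
\[
0\le\frac1{|\Lambda_\ell|}\,\E\Big[\Big(\sum_{v\in\Lambda_\ell}\Psi_v\Big)^2\Big]
=\E[\Psi_0^2]-\sum_{v\neq0}\frac{|\Lambda_\ell\cap(\Lambda_\ell+v)|}{|\Lambda_\ell|}\,\big|\E[\Psi_0\Psi_v]\big| .
\]
Letting $\ell\to\infty$ and using \eqref{lim}, we get $\sum_{v\ne0}|\gamma(v)|\le K^2\,\E[\Psi_0^2]<\infty$. Taking $s=\ind_{\Lambda_\ell}$ in \eqref{lim} then shows that $\sigma^2=\sum_v\gamma(v)\in[c,\kappa]$.

\medskip\noindent\textbf{(Step 2) - Inverting the Laplacian.}
We have $-\Delta\phi=F$, and $F$ has a bounded spectral density. By \eqref{avg}, the spectral measure of $\phi$ has no atom at the origin. Since $G\in\ell^2(\Z^d)$ for $d\ge5$, it follows that $\phi_x=\sum_vG(x-v)F_v$ in $L^2$. Therefore $m=G*\gamma$ and $\E[\phi_0\phi_x]=G*m\,(x)$.

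\medskip\noindent\textbf{(Step 3) - Asymptotics.}
Put $\delta:=m-\sigma^2G$. By \eqref{lim}, $|\delta|\le2\kappa G$. Moreover,
\[
r^{-2}\sum_{|v|\le r}|\delta(v)|\le\sum_w|\gamma(w)|\;r^{-2}\sum_{|v|\le r}|G(v-w)-G(v)|\xrightarrow[r\to\infty]{}0 .
\]
This follows by dominated convergence: the factor multiplying $|\gamma(w)|$ is bounded uniformly in $w$ and $r\ge1$, and it tends to zero for each fixed $w$.

Fix a small $\theta>0$, and split $G*\delta\,(x)=\sum_vG(x-v)\delta(v)$ into three parts.
\begin{itemize}
\item The sites with $|v-x|\le\theta|x|$ contribute at most $C\theta^2|x|^{4-d}$ for large $|x|$, by the pointwise bound on $\delta$.
\item The sites with $|v|\ge|x|/\theta$ contribute at most $C\theta^{d-4}|x|^{4-d}$, for the same reason.
\item The remaining sites contribute at most $C(\theta|x|)^{2-d}\sum_{|v|\le|x|/\theta}|\delta(v)|=o(|x|^{4-d})$.
\end{itemize}
Since $\theta$ is arbitrary, $\E[\phi_0\phi_x]=\sigma^2\,G*G(x)+o(|x|^{4-d})$.

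Finally, $G(x)\sim\frac{\Gamma(d/2-1)}{4\pi^{d/2}}|x|^{2-d}$ by \cite[Theorem 4.3.1]{LL10}. A Riemann sum approximation and the composition formula for Riesz kernels give $G*G(x)\sim\frac{\Gamma(d/2-2)}{16\pi^{d/2}}|x|^{4-d}$. This proves \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Write $\Lambda=\Lambda_L$.

\medskip\noindent\textbf{(Step 1) - Martingale differences and resampling.}
Order $\Z^d$ lexicographically. Let $\cF_v$ and $\cF_{v-}$ be generated by the $\eta_w$ with $w\le v$ and $w<v$ respectively. Then
\[
\GE_\Lambda-\E[\GE_\Lambda]=\sum_{v\in\Lambda}D_v^\Lambda,\qquad D_v^\Lambda:=\E[\GE_\Lambda\mid\cF_v]-\E[\GE_\Lambda\mid\cF_{v-}].
\]
Let $\eta^*$ be an independent copy of $\eta$. For $\theta\in[0,\pi/2]$, let $\eta^{v,\theta}$ be the environment in which $\eta_v$ is replaced by $\eta_v\sin\theta+\eta_v^*\cos\theta$. It has the law of $\eta$, and it is independent of $\dot\eta_v^\theta:=\eta_v\cos\theta-\eta_v^*\sin\theta$. We have $D_v^\Lambda=\E[\GE_\Lambda(\eta^{v,\pi/2})-\GE_\Lambda(\eta^{v,0})\mid\cF_v]$. Differentiating the minimum in $\theta$,
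\begin{equation}\label{D}
D_v^\Lambda=\E\Big[\int_0^{\pi/2}\dot\eta_v^\theta\big(\phi_v^\Lambda(\eta^{v,\theta})\big)\dd\theta\;\Big|\;\cF_v\Big].
\end{equation}
For each $\theta$ the integrand is Gaussian with variance $R(0)$. Hence $\E[(D_v^\Lambda)^4]\le C$.

\medskip\noindent\textbf{(Step 2) - The quadratic variation.}
Define $D_v$ by \eqref{D}, with the infinite-volume $\phi$ in place of $\phi^\Lambda$. The lexicographic order is translation invariant, so $(D_v)$ is stationary and ergodic. By the independence noted above, and since $\|b_x-b_y\|_{L^2}^2\le\kappa|x-y|^2$,
\[
\E\big[(D_v^\Lambda-D_v)^2\big]\le C\,\E\big[(\phi_v^\Lambda-\phi_v)^2\big].
\]
By \eqref{conv} and the ergodic theorem, $|\Lambda|^{-1}\sum_{v\in\Lambda}(D_v^\Lambda)^2$ converges in $L^1$ to $\varsigma^2:=\E[D_0^2]$. The fourth moment bound shows that $|\Lambda|^{-1/2}\max_v|D^\Lambda_v|\to0$ in $L^2$. These are the hypotheses of the martingale central limit theorem \cite[Theorem 2.3]{McL74}, which gives a Gaussian limit with variance $\varsigma^2$.

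\medskip\noindent\textbf{(Step 3) - Positivity of the variance.}
Let $g\in C_c^\infty(\R)$ take values in $[0,1]$ and equal $1$ on a large interval around the origin. Integration by parts gives $\E[\GE_\Lambda W_v(g)]=\E\int b(y-\phi_v^\Lambda)\,g(y)\dd y$. The heights are tight, so for a suitable fixed $g$ this has absolute value at least $\frac12|\int b|$, for all $v$ and $\Lambda$. Bessel's inequality gives $\operatorname{Var}(\GE_\Lambda)\ge c|\Lambda|$. Hence $\varsigma^2=\lim_L|\Lambda|^{-1}\operatorname{Var}(\GE_\Lambda)>0$.
\end{proof}

\end{document}
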